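\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Reconstructing a potential from local data]{Reconstructing a potential
perturbation of the biharmonic operator on an arbitrary manifold from local data}
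\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any smooth compact connected Riemannian manifold of dimension $n\ge3$, a
bounded complex potential $q$ is determined by the Dirichlet--to--Neumann map of
$\Delta_g^2+q$ on any nonempty open subset of the boundary. We prove this and
give a convergent scheme for recovering $q$. No limiting Carleman weight and no
assumption on a ray transform is needed. The result holds for $(-\Delta_g)^m+q$
with any $m\ge1$ and with matrix potentials. It implies that products of
solutions are dense in $L^1$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Throughout, $(M,g)$ is a connected compact smooth Riemannian manifold of
dimension $n\ge3$ with nonempty smooth boundary, and $\Gamma\subset\p M$ is a
nonempty open set. For integers $m,N\ge1$ we consider
\[
\cL_q=(-\Delta_g)^m+q,\qquad q\in L^\infty(M;\C^{N\times N}).
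\]
The perturbed biharmonic operator is the case $m=2$, $N=1$. The proof passes
through systems, so the general case costs nothing more. The trace
$\gamma u=(\p_\nu^ju|_{\p M})_{0\le j<m}$ maps $H^m(M)$ onto
$\mathcal H=\prod_{j<m}H^{m-j-1/2}(\p M)$, with kernel $H^m_0(M)$. Our standing
hypothesis is
\begin{itemize}
\item[(A)] $\cL_q:H^m_0(M)\to H^{-m}(M)$ is invertible.
\end{itemize}
The inverse is denoted by $\cG_q$. For $f\in\mathcal H$ let $u\in H^m(M)$ solve
$\cL_qu=0$, $\gamma u=f$. The Dirichlet--to--Neumann map is given by
\[
\langle\Lambda_qf,h\rangle=\int_M(\nabla^{[m]}u\cdot\nabla^{[m]}v+qu\cdot v)\,dV,
\qquad v\in H^m(M),\quad\gamma v=h.
\]
Here $\nabla^{[m]}$ is $\Delta^{m/2}$ for even $m$ and $\nabla\Delta^{(m-1)/2}$
for odd $m$, and the dot product is bilinear. The local map $\Lambda_q^\Gamma$
is the restriction of this form to $f,h\in C_c^\infty(\Gamma)$.

For the biharmonic operator on Euclidean domains, $\Lambda_q$ determines $q$ by
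\cite{Ik,Is}. Results with partial data, under geometric conditions on the
measurement sets, include \cite{KLU,BK}. On manifolds, uniqueness was proved for
admissible geometries in \cite{AY}, and in \cite{Y1} for conformally
transversally anisotropic (CTA) manifolds whose transversal geodesic ray
transform is injective. These papers extend \cite{DKSU,DKLS}. Yan \cite{Y2},
following \cite{NS,FKOU}, reconstructed a continuous $q$ from the full map
$\Lambda_q$ on a CTA manifold, assuming that this ray transform can be inverted
constructively.

For second order operators, the preprints \cite{O1,O2} of OpenAI recently showed
that data on one boundary patch determine a smooth metric, and a smooth unitary
connection on a trivial bundle of rank two, up to gauge; see \cite{CO} for a
formalization. This includes smooth scalar conductivities. As noted in
\cite{BLU}, those results do not treat general zeroth order terms and do not
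appear to give density of products of solutions. With local data, such density
is known for the Euclidean Laplacian \cite{DKSjU} and for analytic metrics and
coefficients \cite{BLU}. For other recent work on potentials see
\cite{UW1,UW2,CJLT}.

We remove the geometric hypotheses from the theorem of \cite{Y2}, along with the
continuity of $q$ and the need for data on the whole boundary.

\begin{thm}\label{main}
Let $(M,g)$, $\Gamma$, $m$ and $N$ be given, and let
$q\in L^\infty(M;\C^{N\times N})$ satisfy {\rm(A)}.
\begin{itemize}
\item[(i)] If $q'\in L^\infty(M;\C^{N\times N})$ satisfies {\rm(A)} and
$\Lambda_{q'}^\Gamma=\Lambda_q^\Gamma$, then $q'=q$.
\item[(ii)] The step functions $q_k$ defined by \eqref{scheme} converge to $q$
in $L^2(M)$. Each $q_k$ is selected from an explicit finite set, using $k^2$
values of $\Lambda_q^\Gamma$.
\end{itemize}
\end{thm}

\begin{cor}\label{density}
Let $q_1,q_2\in L^\infty(M;\C)$ satisfy {\rm(A)}. The products $u_1u_2$, where
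$\cL_{q_j}u_j=0$ and $\gamma u_j\in C_c^\infty(\Gamma)$, span a dense subspace
of $L^1(M)$.
\end{cor}

\begin{rem}
For $m=N=1$, part (i) solves the local Calder\'on problem for bounded potentials,
which \cite{BLU} lists as open even on Euclidean domains. The corollary solves
the linearized problem on smooth manifolds of dimension $n\ge3$.
\end{rem}

\begin{rem}
The scheme in (ii) is a Tikhonov type minimization whose convergence is deduced
from (i). Unlike the procedure of \cite{Y2}, it does not reduce to a linear
boundary integral equation, and we prove no rate. Dimension two, unbounded
potentials and first order perturbations are not treated.
\end{rem}

We now describe the proof. After writing $\cL_q$ as a system $-\Delta+Q$, we
enlarge step by step the set on which two potentials agree. The following
strategy is taken from \cite{O1,O2}: attach an exterior cap, form a mixed Green
kernel solving the first equation in $x$ and the second in $y$, continue it
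towards the diagonal by interpolation, and let a variable radius shrink to zero
near a frontier point. The use of Green kernels goes back to \cite{LU}, and the
interpolation argument to the theory of separately harmonic functions \cite{Z}.
No theorem of \cite{O1,O2} is used below.

The new ingredient is Proposition \ref{solve}, which takes the place of the
angular estimates on spheres in \cite{O1,O2}. It produces simultaneous solutions
of two Schr\"odinger equations near the diagonal, with nearly prescribed values
on it. We use the $L^2$ method of H\"ormander and Andreotti--Vesentini
\cite{H2,AV} for the commuting pair $\Delta_x\pm\Delta_y$, in a negatively curved
conformal metric. The positivity comes from a commutator identity related to
that of Pestov \cite{PS}. No derivative of the potentials enters.

Section \ref{s2} proves Proposition \ref{solve}. Section \ref{s3} contains the
continuation lemmas, and Section \ref{s4} a local uniqueness result. Theorem
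\ref{main} and Corollary \ref{density} are proved in Section \ref{s5}. Appendix
\ref{app} supplies the estimates for the distance function.

\section{Solving two equations near the diagonal}\label{s2}

In this section $(\cM,g)$ is a complete simply connected manifold of dimension
$n\ge3$, whose curvature tensor $R$ has bounded covariant derivatives of all
orders. We assume that for a smooth function $\rho>0$, a smooth vector field
$\Xi$ and constants $c_0,\eps>0$,
\begin{gather}
\sec\le-\rho^2,\qquad|\Xi|\le\rho,\qquad\dv\Xi\ge c_0\rho^2,\label{h1}\\
\rho+|\nabla\log\rho|\le\eps,\qquad|R|\le\eps\rho,\qquad
|\nabla^jR|\le\eps\rho^2\quad(j=1,2,3).\label{h2}
\end{gather}
Put $f(x,y)=d(x,y)^2/2$ and $\cT=\{f<1\}\subset\cM\times\cM$. On $\cT$ we write
$\rho=\rho(x)$, which is comparable to $\rho(y)$. The number $\eps$ is small, and
its smallness and the constants $c,C$ depend only on $n$ and $c_0$. Matrices
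carry the Hilbert--Schmidt norm.

\begin{prop}\label{solve}
Let $W_1,W_2$ be measurable $N\times N$ matrices on $\cM$ with
$|W_j|\le\eps\rho$. Given $u_0\in C_c^\infty(\cM;\C^{N\times N})$, set
$h_1=(\Delta u_0+u_0W_1)(x)$ and $h_2=W_2(y)u_0(x)$. Then there is
$u\in L^2_{\rm loc}(\cT)$ such that
\begin{gather*}
\Delta_xu+uW_1(x)=0,\qquad\Delta_yu+W_2(y)u=0\quad\text{in }\cT,\\
\|u-u_0(x)\|_{L^2(\{f<1/2\})}\le
C\big(\|\rho^{-1}h_1\|_{L^2(\cT)}+\|\rho^{-1}h_2\|_{L^2(\cT)}\big).
\end{gather*}
\end{prop}

On the product we write $\Delta=\Delta_x+\Delta_y$ and $S=\Delta_x-\Delta_y$.
With $\cP$ denoting parallel transport along the geodesic between $x$ and $y$,
let
\[
\nabla^-b=(\nabla_xb,-\nabla_yb),\qquad Db=\nabla_xb+\cP\nabla_yb.
\]
Let $\p_r$ be the derivative along $\nabla f/|\nabla f|$, and $\nabla^\top$ the
part of the gradient orthogonal to $\nabla f$. The next lemma is proved in
Appendix \ref{app}.

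\begin{lem}\label{geom}
The following hold on $\cT$.
\begin{itemize}
\item[(a)] $|\nabla_xf|^2=|\nabla_yf|^2=2f$,\ \ $\nabla^2f\ge0$,\ \
$\Delta f\ge2n$,\ \ $\nabla^2f(\nabla f,\cdot)=2df$,\ \
$\nabla^2f(\nabla^-f,\cdot)=0$.
\item[(b)] $\nabla^2f(\nabla^-b,\nabla^-\bar b)\ge
c(|Db|^2+\rho^2f|\nabla^\top b|^2)$.
\item[(c)] $|\nabla^2f|+|\nabla\Delta f|+|\Delta^2f|\le C$,\ \
$|\nabla_x^2f-g|+|\nabla_y^2f-g|\le C\eps\rho$,\ \
$|\nabla^2Sf|\le C\eps\rho^2$.
\item[(d)] The field $\hat\Xi=(\Xi(x),\cP\Xi(x))$ satisfies $\hat\Xi f=0$,\
$|\hat\Xi b|\le\rho|Db|$ and $\dv\hat\Xi\ge c_0\rho^2/2$.
\end{itemize}
\end{lem}

For $\lambda\ge1$ define
\[
\phi=\tfrac\lambda2(1-f)^{-2},\qquad\mu=\phi'=\lambda(1-f)^{-3},\qquad
P_+=e^\phi\Delta e^{-\phi},\qquad P_-=e^\phi Se^{-\phi},
\]
where primes are derivatives with respect to $f$. Then
\begin{equation}\label{mu}
\mu+\mu'+\mu''+\mu'''\le76\lambda^{-1}\mu^2,\qquad\mu'\le3\mu^{4/3}.
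\end{equation}
Norms and adjoints refer to $L^2(\cT)$, and we put
$[a]^2=\int\mu(|\nabla a|^2+\mu^2|a|^2)$.

\begin{lem}\label{apriori}
One can fix $\lambda$ so that, for small $\eps$ and all
$a,b\in C_c^\infty(\cT)$,
\begin{gather}
[a]\le C\|P_+a\|,\label{e1}\\
\|\rho a\|^2+\|\rho b\|^2\le
C\big(\|P_-b-P_+a\|^2+\|P_+^*b+P_-^*a\|^2\big).\label{e2}
\end{gather}
\end{lem}

\begin{proof}
The operator $X=[S,f]=2\nabla^-f\cdot\nabla+Sf$ is skew-symmetric. By Lemma
\ref{geom}(a) it commutes with $f$, and $[S,\chi(f)]=\chi'(f)X$ for every smooth
$\chi$. Hence
\[
P_-=S-\mu X,\qquad P_-^*=S+\mu X.
\]
A real symmetric second order operator is determined by its principal symbol and
its value on the constant $1$. This gives
\begin{gather}
-\langle[S,X]b,a\rangle=4\int\nabla^2f(\nabla^-b,\nabla^-\bar a)
-\int(S^2f)\,b\bar a,\label{SX}\\
[\Delta,X]=4S+\mathcal E,\qquad\mathcal E=\dv(e\nabla)+\Delta Sf,\label{DX}
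\end{gather}
where $e=4\operatorname{diag}(\nabla_x^2f-g,\,g-\nabla_y^2f)=O(\eps\rho)$.
Constants are independent of $\lambda$ until it is fixed in Step 3.

\emph{Step 1: the operator $P_-$.} Put
$I=\int\mu\nabla^2f(\nabla^-b,\nabla^-\bar b)$. Integrating
$\dv(\mu|b|^2\hat\Xi)$ gives
$\frac{c_0}2\int\mu\rho^2|b|^2\le2\int\mu\rho|b||Db|$, so
\begin{equation}\label{hardy}
\int\mu\rho^2|b|^2\le CI.
\end{equation}
We have $[P_-^*,P_-]=-2\mu'X^2-2\mu[S,X]$ and
$\nabla^2f(\nabla^-\mu,\cdot)=0$. By \eqref{SX},
\[
\|P_-b\|^2-\|P_-^*b\|^2=2\int\mu'|Xb|^2+8I-2\int\mu(S^2f)|b|^2.
\]
The last term is $O(\eps I)$ by Lemma \ref{geom}(c) and \eqref{hardy}. Thus
\begin{equation}\label{minus}
\|P_-^*b\|^2+I\le\|P_-b\|^2,\qquad\text{and hence}\qquad
\|\mu Xb\|\le\|P_-b\|.
\end{equation}

\emph{Step 2: the operator $P_+$.} Since
$P_+=\Delta+|\nabla\phi|^2-[\Delta,\phi]$, the same computation gives
\[
\|P_+a\|^2\ge\langle[P_+^*,P_+]a,a\rangle
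=8\int\big(\nabla^2\phi(\nabla a,\nabla\bar a)
+\nabla^2\phi(\nabla\phi,\nabla\phi)|a|^2\big)-2\int(\Delta^2\phi)|a|^2.
\]
By Lemma \ref{geom}(a), the first integral is at least
\[
J=\int(2\mu+4f\mu')\big(|\p_ra|^2+4f\mu^2|a|^2\big).
\]
Moreover,
\[
2n\|\mu a\|^2\le\int\dv(\mu^2\nabla f)|a|^2
=-4\Re\int\mu^2\sqrt f\,\bar a\,\p_ra\le J/2,
\]
and $|\Delta^2\phi|\le C\lambda^{-1}\mu^2$ by \eqref{mu}. As $n\ge3$, for large
$\lambda$ we obtain
\begin{equation}\label{plus}
\|P_+a\|^2\ge7J\ge81\|\mu a\|^2.
\end{equation}

\emph{Step 3: the mixed commutator.} We have $[P_+^*,P_-^*]=0$ and
$P_-=P_-^*-2\mu X$. Also $[P_+^*,X]=e^{-\phi}[\Delta,X]e^\phi$, because $X$
commutes with $\phi$. So \eqref{DX} yields
\[
\langle[P_+^*,P_-]b,a\rangle=-8\langle P_-^*b,\mu a\rangle
+2\langle Xb,[P_+,\mu]a\rangle
-2\langle\mathcal E(e^\phi b),e^{-\phi}\mu a\rangle.
\]
By \eqref{minus} and \eqref{plus}, the first term is at most
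$\frac89\|P_-b\|\|P_+a\|$ in modulus. For the second, the formula
$[P_+,\mu]=2\mu'\nabla f\cdot(\nabla-\nabla\phi)+\Delta\mu$ and \eqref{mu} give
$\|\mu^{-1}[P_+,\mu]a\|^2\le C\lambda^{-1}J$. This term is therefore at most
$C\lambda^{-1/2}\|P_-b\|\|P_+a\|$. We now fix $\lambda$ so that the two
coefficients add up to at most $9/10$. Put
\[
\Sigma_s=\int\rho^2\mu^s(|\nabla b|^2+\mu^2|b|^2).
\]
One integration by parts in the third term gives
\begin{equation}\label{mixed}
|\langle[P_+^*,P_-]b,a\rangle|\le\tfrac9{10}\|P_-b\|\|P_+a\|
+C\eps\,\Sigma_1^{1/2}[a].
\end{equation}

\emph{Step 4: gradients.} Both $P=P_+$ and $P=P_+^*$ have the form
$\Delta+O(\mu)\nabla+O(\mu^2)$. If $\varpi>0$ and
$|\nabla\varpi|\le C\mu\varpi$, pairing $Pu$ with $\varpi u$ gives
\begin{equation}\label{cacc}
\int\varpi|\nabla u|^2\le C\int\varpi(\mu^2|u|^2+\mu^{-2}|Pu|^2).
\end{equation}
Since $\mu$ is bounded on $\{f\le1/2\}$, \eqref{plus} bounds $\int\mu^3|a|^2$ by
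$C\|P_+a\|^2$. Then \eqref{cac c} with $\varpi=\mu$ proves \eqref{e1}.

Next we show that
\begin{equation}\label{sigma}
\Sigma_1\le C(I+\|P_+^*b\|^2).
\end{equation}
Apply the Rellich identity
\[
2\Re\int\Delta u\;Y\bar u=\int\big(\dv Y\,|\nabla u|^2
-2\Re\langle\nabla_{\nabla u}Y,\nabla\bar u\rangle\big)
\]
to $u=e^\phi b$ and $Y=\rho^2e^{-2\phi}\nabla f$. Here
$\nabla Y=\rho^2e^{-2\phi}(-2\mu\,df\otimes df+O(1))$, so
\[
8\int\rho^2f\mu\big(|\p_rb+2\sqrt f\mu b|^2-|\nabla^\top b|^2\big)
\le C(\|P_+^*b\|^2+\Sigma_0).
\]
The tangential term is $O(I)$ by Lemma \ref{geom}(b). On expanding the square,
the cross term equals $-8\int\dv(\rho^2f\mu^2\nabla f)|b|^2$, which is
$O(\Sigma_{1/3})$ by \eqref{mu}. This controls the part of $\Sigma_1$ over
$\{f\ge1/2\}$, and the remaining part is $O(\Sigma_{1/3})$. Hence
$\Sigma_1\le C(I+\|P_+^*b\|^2+\Sigma_{1/3})$. For every $\eta>0$ we have
$\Sigma_{1/3}\le\eta\Sigma_1+C_\eta\Sigma_{-2}$. Finally,
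$\Sigma_{-2}\le C(I+\|P_+^*b\|^2)$ by \eqref{hardy} and \eqref{cac c} with
$\varpi=\rho^2\mu^{-2}$. This proves \eqref{sigma}.

\emph{Step 5: conclusion.} The sum in parentheses in \eqref{e2} equals
\[
\|P_-b\|^2+\|P_+a\|^2+\|P_+^*b\|^2+\|P_-^*a\|^2
-2\Re\langle[P_+^*,P_-]b,a\rangle.
\]
By \eqref{mixed}, \eqref{e1}, \eqref{sigma} and \eqref{minus}, it is at least
$\frac1{20}(\|P_-b\|^2+\|P_+a\|^2)$ for small $\eps$. Now \eqref{e2} follows
from \eqref{hardy}, \eqref{minus} and \eqref{plus}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solve}]
It suffices to treat $W_j\in C_c^\infty$. Indeed, in general we approximate
$W_j$ almost everywhere by such matrices bounded by $2\eps\rho$, and take a weak
$L^2_{\rm loc}$ limit of the solutions constructed below.

Let $W_1$ act by right multiplication by $W_1(x)$, and $W_2$ by left
multiplication by $W_2(y)$. The operators
\[
\sA=e^{-\phi}(\Delta+W_1+W_2)e^\phi,\qquad\sB=e^{-\phi}(S+W_1-W_2)e^\phi
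\]
commute. They differ from $P_+^*$ and $P_-^*$ by multipliers of size
$O(\eps\rho)$. For small $\eps$, Lemma \ref{apriori} thus gives
$[a]\le C\|\sA^*a\|$ and
\[
\|\rho a\|^2+\|\rho b\|^2\le C\big(\|\sB^*b-\sA^*a\|^2+\|\sA b+\sB a\|^2\big).
\]
Put $v_0=e^{-\phi}u_0(x)$, so that $\sA v_0=e^{-\phi}(h_1+h_2)$ and
$\sB v_0=e^{-\phi}(h_1-h_2)$. Apply the Hahn--Banach theorem to the functional
\[
(\sB^*b-\sA^*a,\ \sA b+\sB a)\longmapsto
\langle b,\sB v_0\rangle-\langle a,\sA v_0\rangle.
\]
We get $v,w\in L^2(\cT)$ with $\|v\|\le C\sum_j\|\rho^{-1}h_j\|$ and
\[
\sA^*w=\sB(v_0-v),\qquad\sB^*w=-\sA(v_0-v).
\]
If $w=0$, then $u=e^\phi(v_0-v)$ has the required properties.

Since $\sA$ and $\sB$ commute, $w$ solves the elliptic equation
$(\sA\sA^*+\sB\sB^*)w=0$. Interior estimates on balls of radius $c/\mu$ show
that $\mu^{-j}\nabla^jw\in L^2$ for $j\le2$. Let
$\theta=\exp(-\eta(1-f)^{-1/2})$ and $z=\theta w$, where $0<\eta<1$. Then
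$\mu^k\nabla^jz\in L^2$ for all $k$ and $j\le2$. As $\cM$ is complete, $z$ and
$\theta z$ are limits of test functions in these norms. We may therefore apply
$[z]\le C\|\sA^*z\|$, and pair the equation with $\theta^2w$:
\[
\sum_{P\in\{\sA^*,\sB^*\}}
\langle\theta P\theta^{-1}z,\ \theta^{-1}P\theta z\rangle=0.
\]
We have $|\nabla\log\theta|\le C\eta\mu^{1/2}$ and
$|\nabla^2\log\theta|\le C\eta\mu$. Consequently
\[
\|\theta^{\pm1}P\theta^{\mp1}z-Pz\|\le C\eta[z]\le C\eta\|\sA^*z\|.
\]
For small $\eta$ this forces $\sA^*z=0$. Hence $z=0$ and $w=0$.
\end{proof}

\section{Continuation of separate solutions}\label{s3}

Let $Q_1,Q_2$ be bounded measurable $N\times N$ matrices on a Riemannian
manifold with metric $g$. For a matrix function $H(x,y)$ put
\[
L_jH=-\Delta_xH+Q_j(x)H,\qquad L_j'H=-\Delta_yH+HQ_j(y).
\]
We call $K$ a \emph{separate solution} if $L_1K=L_2'K=0$. A \emph{Green kernel}
for $Q_j$ is a function $G_j\in L^r_{\rm loc}$, for some $r>1$, with
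$L_jG_j=L_j'G_j=\delta(x,y)I$. Since $\Delta_x+\Delta_y$ is elliptic, separate
solutions lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$. So do Green kernels off
the diagonal.

A smooth real function $\beta$ is \emph{pseudoconvex} at $x_0$ if
$d\beta(x_0)\ne0$ and, for some metric conformal to $g$,
\[
\nabla^2\beta(\xi,\xi)+\nabla^2\beta(\nabla\beta,\nabla\beta)>0\quad
\text{at $x_0$ whenever }\xi\perp\nabla\beta,\ |\xi|=|\nabla\beta|.
\]
This condition is open in $C^2$. By H\"ormander's theorem
\cite[Chapter VIII]{H1}, it implies
\begin{equation}\label{carl}
\tau^3\|e^{\tau\beta}u\|^2+\tau\|e^{\tau\beta}\nabla u\|^2
\le C\|e^{\tau\beta}\Delta u\|^2
\end{equation}
for large $\tau$ and $u\in H^2$ supported near $x_0$. Applied to each component,
\eqref{carl} absorbs bounded matrix terms of order at most one. In particular,
unique continuation holds for all the systems below, and for separate solutions.

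Let $A,E\subset B$ be nonempty bounded open sets, with $B$ connected. We say
that $(A,E,B)$ has \emph{exponent} $\theta\in(0,1)$ if
\[
\|u\|_{L^2(E)}\le C\|u\|_{L^2(A)}^\theta\|u\|_{L^2(B)}^{1-\theta}
\]
for all $u\in L^2(B;\C^N)$ solving $(-\Delta+Q_1)u=0$ or $(-\Delta+Q_2^t)u=0$.
If $E\Subset B$, some exponent exists, by the standard three ball inequality that
follows from \eqref{carl}. We also need a quantitative version.

\begin{lem}\label{three}
Let $\beta$ be pseudoconvex at $x_0$, with $\beta(x_0)=0$. Use coordinates
centered at $x_0$ in which $\beta=x_1$, and let $B_0$ be a small ball centered
at $0$. For small $0<s\le t$ there is $\eta>0$ such that the sets
\[
A=B_0\cap\{x_1>s\},\qquad E=\{-\eta<x_1<2t,\ |x'|<\eta\},\qquad
B=B_0\cap\{x_1>-t\}
\]
have an exponent $\theta>t/(s+t)$.
\end{lem}

\begin{proof}
For small $c>0$, \eqref{carl} holds on $B_0$ with the weight
$\beta_0=x_1-c|x|^2$. Apply it to $\chi_1(x_1)\chi_2u$. Here
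$\chi_2\in C_c^\infty(B_0)$ equals $1$ on $\frac12B_0$, while $\chi_1$ equals $1$
on $[-t+2\eta,s+\eta]$ and is supported in $[-t+\eta,s+2\eta]$.

Where $x_1\ge s+\eta$, the commutator is supported in a compact subset of $A$ on
which $\beta_0\le s+2\eta-cs^2$. On the rest of its support,
$\beta_0\le-t+2\eta-c(t-2\eta)^2$ if $t$ is small. On $E\setminus A$ the cutoff
equals $1$ and $\beta_0\ge-2\eta$. For small $\eta$, interior estimates now give
\[
\|u\|_{L^2(E)}\le C\big(e^{\tau s'}\|u\|_{L^2(A)}+e^{-\tau t'}\|u\|_{L^2(B)}\big)
\]
for all large $\tau$, with $0<s'<s$ and $t'>t$. Optimizing in $\tau$ yields
$\theta=t'/(s'+t')$.
\end{proof}

\begin{lem}\label{cross}
Let $(A_j,E_j,B_j)$, $j=1,2$, have exponents $\theta_j$ with
$\theta_1+\theta_2>1$. Let $K$ be a square integrable separate solution on
$(A_1\times B_2)\cup(B_1\times A_2)$. Then there is a separate solution on
$E_1\times E_2$ that equals $K$ on $E_1\times(A_2\cap E_2)$.
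\end{lem}

\begin{proof}
Consider the Hilbert space of $L^2(B_1)$ solutions of $(-\Delta+Q_1)u=0$.
Restriction to $A_1$ is an injective contraction $\mathcal R$ on it. For
$k\ge0$, let $\Pi_k$ be the spectral projection of
$(\mathcal R^*\mathcal R)^{1/2}$ for $(e^{-k-1},e^{-k}]$. Acting on columns,
define
\[
K_k(\cdot,y)=\Pi_k(\mathcal R^*\mathcal R)^{-1}\mathcal R^*
\big(K(\cdot,y)|_{A_1}\big),\qquad y\in B_2.
\]
This is a separate solution on $B_1\times B_2$, with $L^2$ norm $O(e^k)$. For
$y\in A_2$ it equals $\Pi_kK(\cdot,y)$. Hence its norm on $B_1\times A_2$ is
$O(1)$, and $\sum_kK_k=K$ there. Also
$\|K_k(\cdot,y)\|_{L^2(A_1)}\le e^{-k}\|K_k(\cdot,y)\|_{L^2(B_1)}$. Using the
exponent in $x$, and then the exponent in $y$ with H\"older's inequality, we get
\[
\|K_k\|_{L^2(E_1\times E_2)}\le Ce^{-k\theta_1}\|K_k\|_{L^2(B_1\times E_2)}
\le Ce^{-k(\theta_1+\theta_2-1)}.
\]
So $\sum_kK_k$ converges in $L^2(E_1\times E_2)$.
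\end{proof}

\begin{lem}\label{lewy}
Let $\tilde g$ be a complete metric of negative curvature on a simply connected
open set, conformal to $g$, with distance $\tilde d$. Let
$\tilde d(x_0,y_0)=r>0$. Every separate solution defined on $\{\tilde d>r\}$
near $(x_0,y_0)$ extends to a neighborhood of that point.
\end{lem}

\begin{proof}
Let $o$ be the midpoint of the geodesic from $y_0$ to $x_0$. Take a small
hypersurface through $o$, orthogonal to this geodesic, with vanishing second
fundamental form at $o$. The corresponding normal Jacobi fields $J\not\equiv0$
have $J'=0$ at $o$, and $\langle J,J'\rangle$ is strictly increasing. Hence there
are no focal points, and the signed distance $\beta$ to the hypersurface is smooth
near the geodesic. Choose its sign so that $\beta(x_0)=r/2$. On
$(\nabla\beta)^\perp$, the Hessian of $\beta$ is positive definite at $x_0$ and
negative definite at $y_0$, while $\nabla^2\beta(\nabla\beta,\cdot)=0$.

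For $(x,y)$ near $(x_0,y_0)$ the connecting geodesic stays in the domain of
$\beta$, so $\tilde d(x,y)\ge\beta(x)-\beta(y)$. For small $c>0$ the functions
\[
\beta_1(x)=\beta(x)-r/2-c\,\tilde d(x,x_0)^2,\qquad
\beta_2(y)=-\beta(y)-r/2-c\,\tilde d(y,y_0)^2
\]
are pseudoconvex at $x_0$ and $y_0$. Locally
$\{\beta_1+\beta_2\ge0\}\setminus\{(x_0,y_0)\}\subset\{\tilde d>r\}$. Apply Lemma
\ref{three} to each $\beta_j$ with $s=t$. Both exponents exceed $1/2$, and the
closure of the cross lies in $\{\tilde d>r\}$. Lemma \ref{cross} gives a separate
solution on $E_1\times E_2$. By unique continuation it equals the given one on
$(E_1\times E_2)\cap\{\beta_1+\beta_2>0\}$, which is convex in our coordinates.
It therefore equals it on $\{\tilde d>r\}$ near $(x_0,y_0)$.
\end{proof}

\section{A local uniqueness result}\label{s4}

\begin{prop}\label{local}
Let $g$ be a smooth metric on $\{|x|<4\}\subset\mathbb R^n$, $n\ge3$, and let
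$p=(0,\dots,0,1)$. Let $V$ be an open subset of this ball containing
$\{1\le|x|<4,\ x_n>0\}\setminus\{p\}$. Let $G_j$ be Green kernels for bounded
matrices $Q_j$, $j=1,2$. If $Q_1=Q_2$ on $V$ and $G_1=G_2$ on $V\times V$, then
$Q_1=Q_2$ near $p$.
\end{prop}

\begin{proof}
Put $\Omega=\{|x|\le3\}$, $\cB=\{|x|<2\}$ and $F=Q_1-Q_2$. For $c>0$ smooth and
$\tilde g=c^{4/(n-2)}g$ we shall use the identity
\begin{equation}\label{conf}
\Delta_g(cu)=c^{\frac{n+2}{n-2}}\Delta_{\tilde g}u+(\Delta_gc)u.
\end{equation}

\emph{Step 1: a family of conformal metrics.} Let $r=|x|^2$ and
$\psi=e^{3lr}-e^{3l}$. The Hessian of $\psi$ for the metric $e^{2lr}g$ is
\[
3le^{3lr}\big(\nabla_g^2r+l\,dr\otimes dr+l|dr|_g^2\,g\big).
\]
For large $l$ it is positive definite on $\overline\cB$. By \eqref{conf}, a
conformal change preserves the hypotheses, with $G_j$ replaced by
$c(x)^{-1}G_jc(y)^{-1}$, and multiplies $F$ by a positive function. So we assume
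that $\nabla_g^2\psi>0$ on $\overline\cB$. Note that $\psi(p)=0$, and write
$\cB=\{\psi<c_1\}$.

For small $\delta>0$ and $T\ge1$ define on $\cB$
\[
\sigma=(c_1-\psi)\,T^{-1}\log\big(1+e^{-T(\psi+\delta)}\big),\qquad
\rho=\rho_0e^{-A\psi}\sigma^3,\qquad\tilde g=\rho^{-2}g.
\]
The constants $A$ (large) and then $\rho_0$ (small) will not depend on $T$ or
$\delta$. The function $s(u)=\log(1+e^u)$ is increasing and log-concave, and
$|(\log s)^{(j)}|\le C_j\min(1,s^{-j})$. Thus $\sigma$ is uniformly bounded, and
$\omega=-\log\rho$ is a convex function of $\psi$ with derivative at least $A$.
Moreover,
\begin{equation}\label{omega}
|\nabla^j\omega|\le C_j\sigma^{-j}\ \text{ on }\cB,\qquad
|\nabla^j\omega|\le C_jT^j\ \text{ on }\{|x|\le3/2\},\qquad j\ge1.
\end{equation}

The metric $\tilde g$ is complete on $\cB$. Its curvature on a plane $\Pi$ is
\[
\rho^2\big(\sec_g\Pi-\tr_\Pi\nabla^2\omega-|\nabla\omega|^2_{\Pi^\perp}\big)
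\le-\rho^2
\]
once $A$ is large. For small $c>0$, the field $\Xi=c\rho^2\nabla\psi$ has
$|\Xi|_{\tilde g}\le\rho$ and
\[
\dv_{\tilde g}\Xi=c\rho^2\big(\Delta\psi
+(n-2)\langle\nabla\omega,\nabla\psi\rangle\big)\ge c_0\rho^2.
\]
Put $\kappa=\rho/\sigma$. By \eqref{omega} and scaling,
$|\tilde\nabla\omega|_{\tilde g}\le C\kappa$ and
$|\tilde\nabla^j\tilde R|_{\tilde g}\le C_j\kappa^{j+2}$. Also
\[
\rho\le C\kappa,\qquad\kappa\le C\rho_0,\qquad\kappa^2\le C\rho_0\rho,\qquad
\kappa^3\le C\rho_0\rho^2.
\]
So $(\cB,\tilde g)$ satisfies \eqref{h1} and \eqref{h2} with $\eps=C\rho_0$. The
matrices
\[
W_j=\rho^{\frac{n+2}2}\big(\Delta_g\rho^{-\frac{n-2}2}\big)I-\rho^2Q_j
\]
are $O(\kappa^2)$. We fix $\rho_0$ so that Proposition \ref{solve} applies to
them for every $T$.

For fixed $\delta$, the metrics $\tilde g$ are smooth and comparable to $g$ on
$\{\psi\le-3\delta/2\}$, uniformly in $T$. In addition,
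\begin{equation}\label{size}
\rho\le CT^{-3}e^{-3T(\psi+\delta)}\ \text{ on }\cB,\qquad
\rho\ge cT^{-3}e^{-3T\delta}\ \text{ on }\{\psi\le0\}.
\end{equation}

\emph{Step 2: a first continuation.} Off the diagonal, define $K_0=G_1$ if
$y\in V$ and $K_0=G_2$ if $x\in V$. This is a well defined separate solution. We
claim that for each small ball $B_*$ centered at $p$ there are a smaller
concentric ball $B$ and a separate solution near
$(\Omega\setminus B_*)\times\overline B$ that agrees with $K_0$ on their common
domain. The same is true with the variables interchanged.

To see this, put $x_*=5p/2\in V$. Take
$B_1=\{|x|<7/2\}\setminus\frac13\overline{B_*}$, a connected open $E_1\Subset B_1$
containing $\Omega\setminus B_*$, and a small ball $A_1\subset V$ about $x_*$.
This triple has some exponent $\theta_1>0$. Lemma \ref{three}, with $\beta=\psi$
and $s\ll t$, gives a triple in $\frac14B_*$ with $A_2\subset V$ and
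$\theta_2>1-\theta_1$. Apply Lemma \ref{cross} to $K_0$. The result equals $K_0$
on $E_1\times(A_2\cap E_2)$. By unique continuation in $y$ it equals $K_0$ on
$(E_1\cap V)\times E_2$. By unique continuation in $x$ it then equals $K_0$ on
$E_1\times(E_2\cap V)$. The claim follows.

\emph{Step 3: continuation up to the diagonal.} Let $Z\Subset\cB$ be open, with
$\Omega\setminus Z$ connected. Call $Z$ \emph{admissible at} $y_0\in\cB$ if there
is a separate solution near $(\Omega\setminus Z)\times\{y_0\}$ that equals $G_2$
near $(x_*,y_0)$. The germ of this solution is unique, and admissibility is an
open condition on $y_0$. It persists if $Z$ is enlarged within the same class of
sets.

Fix $B_*$ and $B$ as in Step 2. Then $B_*$ is admissible at every point of
$\overline B$. At $y_0\in V$ every small ball about $y_0$ is admissible, with
solution $G_1$. Apply Step 2 again, with the variables interchanged and
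$\frac12B$ in place of $B_*$. We obtain a ball $B_{**}\subset\frac12B$ about $p$
and a solution near $\overline{B_{**}}\times\p B$. The compact set
$\overline{B_*}\setminus(V\cup B_{**})$ lies in $Z_0=\{\psi<-2\delta\}$ for some
$\delta>0$.

Let $y_0\in\p B\setminus V$, so that $y_0\in Z_0$. For $y$ near $y_0$ we have
three solutions: one for $x$ near $\Omega\setminus B_*$, one for $x\in B_{**}$,
and $K_0$ for $x\in V$. The first two have disjoint domains and agree with the
third. Hence $Z_0$ is admissible at $y_0$.

For $y\in\overline B$, let $\mathsf r(y)$ be the infimum of the radii of
$\tilde g$--balls centered at $y$ that are admissible at $y$. This function is
finite and upper semicontinuous. On $\p B$ it is at most a constant $r_1>0$
independent of $T$, since the $\tilde g$--diameter of $Z_0$ is bounded. By
uniqueness, the germs fit together to a separate solution $K$ on the open set
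where $y\in B$ and $\tilde d(x,y)>\mathsf r(y)$.

Suppose that $r=\max_{\overline B}\mathsf r>r_1$. The maximum is attained at some
$y_0\in B$. Lemma \ref{lewy} extends $K|_{\{\tilde d>r\}}$ across every point
$(x_0,y_0)$ with $\tilde d(x_0,y_0)=r$. Choose the domains of these extensions to
be products of an interval in $\tilde d$ and an open subset of $\{\tilde d=r\}$.
Every component of an overlap then meets $\{\tilde d>r\}$, so the extensions
agree. By compactness of the sphere, $\mathsf r(y_0)<r$, a contradiction.

Thus $\mathsf r\le r_1$ on $B$ for every $T$. For
$y\in B'=B\cap\{\psi>-\delta\}$, the $\tilde g$--ball about $y$ of radius $r_1+1$
shrinks to $y$ as $T\to\infty$, by \eqref{size}. We have obtained a separate
solution $K$ on $\{x\in\Omega,\ y\in B',\ x\ne y\}$. It equals $G_1$ for
$y\in V$, by unique continuation in $x$.

\emph{Step 4: an integral identity.} Choose $\chi\in C_c^\infty(B')$ equal to $1$
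near $p$. We now choose a new $\delta>0$, so small that
$\supp\nabla\chi\setminus V\subset\{\psi<-2\delta\}$, and use the corresponding
metrics $\tilde g$. Note that $F=0$ on $B'\cap\{\psi>0\}$.

The function $\Phi=K-G_1$ satisfies $L_1\Phi=0$ and $L_2'\Phi=G_1F(y)$ off the
diagonal, and it vanishes for $y\in V$. Let $\Theta(x,y)$ be a smooth cutoff,
equal to $1$ near the diagonal and supported in $\{\tilde d<1/2\}$. We take it
independent of $T$ for $\psi(y)\le-2\delta$, and supported there in
$\{\psi(x)\le-7\delta/4\}$. Put
\[
a=G_1F(y)-L_2'\big((1-\Theta)\Phi\big),\qquad b=L_1\big((1-\Theta)\Phi\big).
\]
Both functions vanish outside $\supp\Theta$, and for $y\in V$. Since $L_1$ and
$L_2'$ commute, $L_1a+L_2'b=\delta(x,y)F(y)$.

Suppose that $u$ solves the transposed equations
\begin{equation}\label{transp}
-\Delta_xu+uQ_1(x)=0,\qquad-\Delta_yu+Q_2(y)u=0\quad\text{in }\{\tilde d<1\}.
\end{equation}
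Then $u\in W^{2,p'}_{\rm loc}$ for all $p'<\infty$, and we can test with
$\chi(y)u$:
\begin{equation}\label{ident}
\int\chi(y)\tr\big(u(y,y)F(y)\big)\,dV
=-\iint\tr\big(([\Delta_y,\chi]u)\,b\big)\,dV\,dV.
\end{equation}
The last integrand is supported in a fixed compact set $\mathcal K$ on which
$\psi(y)\le-2\delta$ and $\psi(x)\le-7\delta/4$. There $b$ is bounded and
independent of $T$.

\emph{Step 5: conclusion.} Let $\varphi$ be a smooth matrix with compact support
in $B'\cap\{\psi>-\delta/n\}$. Put $\rho_+=\max_{\supp\varphi}\rho$ and
$\rho_-=\min_{\{\psi\le0\}}\rho$. Apply Proposition \ref{solve} on
$(\cB,\tilde g)$ with $u_0=\rho^{n-2}\varphi$. Call the solution $\tilde u$, and
put $v=u_0(x)-\tilde u$. By \eqref{conf}, the function
$u=(\rho(x)\rho(y))^{-(n-2)/2}\tilde u$ solves \eqref{transp}. On the diagonal,
\[
u(y,y)=\varphi(y)-\rho^{2-n}v(y,y).
\]

By the second bound in \eqref{omega}, $|h_1|+|h_2|\le CT^2\rho^n$, and the $h_j$
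vanish unless $x\in\supp\varphi$. Since $d\tilde V=\rho^{-n}dV$, we get
\[
\iint_{\{\tilde d<1\}}|v|^2\,d\tilde V\,d\tilde V
\le CT^4\int_{\supp\varphi}\rho^{n-2}\,dV\le CT^4\rho_+^{n-2}.
\]
By \eqref{size} this tends to zero as $T\to\infty$. Near $\mathcal K$ we have
$u_0(x)=0$, and $\rho$ is bounded below. Interior estimates show that $u$ and
$\nabla u$ tend to zero in $L^2(\mathcal K)$. So the right side of \eqref{ident}
tends to zero.

We have $|\Delta_{\tilde g\oplus\tilde g}v|\le C|v|+|h_1|+|h_2|$. The local
boundedness estimate on balls of radius $1/4$, which is uniform by \eqref{h2},
gives
\[
\int_{\cB}|v(y,y)|^2\,d\tilde V\le CT^4\rho_+^{n-2}.
\]
Using $\rho^{4-n}\le\rho_-^{3-n}$ on $\{\psi\le0\}$, and then \eqref{size}, we
find
\[
\int_{\{\psi\le0\}}|\rho^{2-n}v(y,y)|^2\,dV\le CT^4\rho_-^{3-n}\rho_+^{n-2}
\le CT^Ce^{-6T\delta/n}\longrightarrow0.
\]
Hence \eqref{ident} yields $\int\chi\tr(\varphi F)\,dV=0$. As $\varphi$ is
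arbitrary, $F=0$ near $p$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

\begin{proof}[Proof of (i)]
Write $q_1=q$ and $q_2=q'$. Push the boundary outwards over a compact subset of
$\Gamma$, and extend $g$ smoothly. This gives a compact connected manifold
$\hat M\supset M$ with smooth boundary, such that
$U=\hat M^{\rm int}\setminus M$ is nonempty and
$\hat M^{\rm int}\cap\p M\subset\Gamma$.

Extend both potentials by $tI$ on $U$. For large $t$ they satisfy (A) on
$\hat M$. Otherwise, by the Fredholm alternative, for one of them there are
$t\to\infty$ and null solutions $u_t\in H_0^m(\hat M)$ with $\|u_t\|_{L^2}=1$.
The energy identity bounds $\|u_t\|_{H^m}^2+t\|u_t\|^2_{L^2(U)}$. A weak limit is
then a nonzero null solution in $H^m_0(M)$, contradicting (A). Fix such a $t$,
and let $\hat\cG_j$ be the inverses on $\hat M$.

For $h\in C_c^\infty(U)$ let $u_1=\hat\cG_1h$. Its trace $\gamma u_1$ on $\p M$
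lies in the closure of $C_c^\infty(\Gamma)$ in $\mathcal H$. Inside $M$, replace
$u_1$ by the solution of $\cL_{q_2}u=0$ with the same trace. The new function
belongs to $H^m_0(\hat M)$. Since $\Lambda_{q_1}^\Gamma=\Lambda_{q_2}^\Gamma$, it
solves $\cL_{q_2}u=h$ weakly in $\hat M$. Hence
\begin{equation}\label{cap}
\hat\cG_1h=\hat\cG_2h\quad\text{on }U,\qquad h\in C_c^\infty(U).
\end{equation}

Let $Q_j$ be the $m\times m$ block matrix with $-I$ on the superdiagonal, $q_j$
in the lower left corner, and zeros elsewhere. For $h=(h_0,\dots,h_{m-1})$ in
$L^2$, with compact support in $\hat M^{\rm int}$, define
\[
u_0=\hat\cG_j\sum_{i<m}(-\Delta)^{m-1-i}h_i,\qquad
u_{i+1}=-\Delta u_i-h_i\quad(0\le i<m-1).
\]
Here $u_0\in L^2$ is defined by transposition, since the inverse of the
transposed problem maps $L^2$ to $H^{2m}$. The vector $u=(u_i)$ solves
$(-\Delta+Q_j)u=h$. Conversely, if $h=(-\Delta+Q_j)\varphi$ for a test function
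$\varphi$, then $u=\varphi$. By interior regularity, $h\mapsto u$ maps
$L^s_{\rm comp}$ to $L^\infty_{\rm loc}$ for large finite $s$. Its kernel $G_j$
is therefore a Green kernel for $Q_j$ on $\hat M^{\rm int}$. By \eqref{cap},
$G_1=G_2$ on $U\times U$.

Consider the largest open subset of $\hat M^{\rm int}$ on which $Q_1=Q_2$ almost
everywhere. Let $V$ be a component of it that meets $U$. The difference
$G_1-G_2$ is a separate solution on $V\times V$, so it vanishes there by unique
continuation.

Suppose that $V\ne\hat M^{\rm int}$. Then some coordinate ball in $V$ touches
$\p V$ at a point $p\in\hat M^{\rm int}$. Choose coordinates $y$ centered at $p$
in which $V\supset\{y_n>0\}$. For small $\eta>0$ set
\[
y'=\eta x',\qquad y_n=\eta(x_n-1+|x'|^2).
\]
In the chart $\{|x|<4\}$ the hypotheses of Proposition \ref{local} hold. Hence
$Q_1=Q_2$ near $p$, and so $p\in V$. This contradiction shows that $q_1=q_2$.
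\end{proof}

We shall use the following identity, which is immediate from the definition of
$\Lambda_q$:
\begin{equation}\label{aless}
\langle(\Lambda_p-\Lambda_q)f,h\rangle=\int_M(p-q)u\cdot v\,dV,
\end{equation}
where $\cL_pu=0$, $\gamma u=f$, $\cL_{q^t}v=0$ and $\gamma v=h$.

\begin{proof}[Proof of (ii)]
Choose a sequence $f_i$ dense in the unit ball of $C_c^\infty(\Gamma)$ for the
norm of $\mathcal H$. Fix a smooth triangulation of $M$, and subdivide each
simplex edgewise into $k^n$ cells. The operator $\Pi_k$ of averaging over cells
satisfies the Poincar\'e inequality
$\|w-\Pi_kw\|_{L^1}\le Ck^{-1}\|\nabla w\|_{L^1}$.

Let $\mathcal S_k$ be the finite set of potentials $p$ that are constant on the
cells, have entries in $k^{-1}(\mathbb Z+i\mathbb Z)$, are bounded by $k$, and
satisfy (A). It contains $0$. Put
\[
\mathcal N(p)=\|p\|_{L^\infty}+\|p\|_{L^2}+\|\cG_p\|_{H^{-m}\to H^m_0},
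\]
and choose
\begin{equation}\label{scheme}
q_k\in\operatorname*{argmin}_{p\in\mathcal S_k}\Big(\mathcal N(p)
+\sqrt k\max_{i,j\le k}|\langle(\Lambda_p-\Lambda_q)f_i,f_j\rangle|\Big).
\end{equation}

Let $p_k$ be obtained by rounding the entries of $\Pi_kq$. Then
$|\int(q-p_k)u\cdot v\,dV|\le Ck^{-1}\|u\|_{H^1}\|v\|_{H^1}$. Hence
$p_k\in\mathcal S_k$ for large $k$, and $\cG_{p_k}\to\cG_q$ in norm. By
\eqref{aless}, $\|\Lambda_{p_k}-\Lambda_q\|=O(k^{-1})$. Since averaging does not
increase $L^2$ or $L^\infty$ norms, the minima in \eqref{scheme} have upper limit
at most $\mathcal N(q)$.

Suppose that a subsequence of $q_k$ converges to $p$ weakly-$*$ in $L^\infty$. By
Rellich's theorem, $\int(q_k-p)u\cdot v\,dV\to0$ along it, uniformly for $u,v$ in
bounded sets of $H^m$. The inverses $\cG_{q_k}$ are uniformly bounded, so $p$
satisfies (A). Moreover $\cG_{q_k}\to\cG_p$ and $\Lambda_{q_k}\to\Lambda_p$ in
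norm. The maximum in \eqref{scheme} is $O(k^{-1/2})$ at $q_k$, whence
$\Lambda_p^\Gamma=\Lambda_q^\Gamma$. By (i), $p=q$.

Thus the whole sequence converges to $q$ weakly-$*$. Each of the three terms of
$\mathcal N$ is lower semicontinuous along it, and
$\limsup\mathcal N(q_k)\le\mathcal N(q)$. Therefore
$\|q_k\|_{L^2}\to\|q\|_{L^2}$, and $q_k\to q$ in $L^2(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
Let $F\in L^\infty(M)$ annihilate all the products. The potentials
\[
p=\begin{pmatrix}q_1&F\\0&q_2\end{pmatrix},\qquad
q=\begin{pmatrix}q_1&0\\0&q_2\end{pmatrix}
\]
satisfy (A). In \eqref{aless} the integrand is $Fv_1u_2$, where
$\cL_{q_1}v_1=0$ and $\cL_{q_2}u_2=0$. Hence
$\Lambda_p^\Gamma=\Lambda_q^\Gamma$, and $F=0$ by Theorem \ref{main}(i). The
Hahn--Banach theorem completes the proof.
\end{proof}

\appendix
\section{Estimates for the squared distance}\label{app}

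\begin{proof}[Proof of Lemma \ref{geom}]
By the Cartan--Hadamard theorem, $f$ is smooth. Let $\zeta:[0,1]\to\cM$ be the
geodesic from $y$ to $x$, and put $\mathcal R(t)=R(\cdot,\dot\zeta)\dot\zeta$.
Then $\nabla f=(\dot\zeta(1),-\dot\zeta(0))$ and $|\dot\zeta|^2=2f$.
Differentiating $|\nabla_xf|^2=|\nabla_yf|^2=2f$ gives the two identities for
$\nabla^2f$ in (a).

Let $J$ be the Jacobi field with $J(1)=\xi$ and $J(0)=\eta$. The second variation
formula and \eqref{h1} give
\[
\nabla^2f\big((\xi,\eta),(\xi,\eta)\big)
=\int_0^1\big(|J'|^2-\langle\mathcal RJ,J\rangle\big)\,dt
\ge\int_0^1\big(|J'|^2+c\rho^2f|J^\perp|^2\big)\,dt,
\]
where $\perp$ denotes the part orthogonal to $\dot\zeta$. The right side is at
least $|\xi-\cP\eta|^2$, which completes (a). It is also at least
$c\rho^2f(|\xi^\perp|^2+|\eta^\perp|^2)$. Take $(\xi,\eta)=\nabla^-b$. The only
remaining component of $\nabla^\top b$ is the one along
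$(\dot\zeta(1),\dot\zeta(0))$, and it is bounded by $|Db|$. This proves (b).

For (c), use a parallel frame along $\zeta$. By \eqref{h2}, $\mathcal R$ and its
first two derivatives in $(x,y)$ are $O(\eps\rho)$. Likewise $d\mathcal R/dt$ and
its first two derivatives in $(x,y)$ are $O(\eps\rho^2)$. Solving the boundary
value problem $J''+\mathcal RJ=0$ by a Neumann series, we get $|\nabla^2f|\le C$
and
\[
\nabla_x^2f=I-\int_0^1t^2\mathcal R\,dt+E_1,\qquad
\nabla_y^2f=I-\int_0^1(1-t)^2\mathcal R\,dt+E_2.
\]
The $E_j$ are at least quadratic in $\mathcal R$, so they and their first two
derivatives are $O(\eps^2\rho^2)$. Taking traces and integrating by parts,
\[
Sf=-\int_0^1t(1-t)\frac d{dt}\tr\mathcal R\,dt+\tr(E_1-E_2).
\]
All the bounds in (c) follow.

Finally, the formula for $\nabla f$ gives $\hat\Xi f=0$, and
$\hat\Xi b=\langle\Xi,Db\rangle$. The derivative of $\cP$ with respect to an
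endpoint is an integral of the curvature along $\zeta$. Hence
$\dv\hat\Xi=\dv\Xi(x)+O(\eps\rho|\Xi|)\ge c_0\rho^2/2$ for small $\eps$. This
proves (d).
\end{proof}

\end{document}
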